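# Simulated annealing samples mean-field spin glasses up to the dynamical transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every mixed $p$-spin glass without external field, spherical or Ising, we prove that simulated annealing samples the Gibbs measure in polynomial time, to any inverse-polynomial accuracy in total variation, at every inverse temperature below the predicted dynamical threshold $\beta_d$. Earlier algorithms for $p\ge3$ stop at or before the stochastic localization threshold. On the sphere we also prove the converse: throughout $(\beta_d,\beta_c)$ the measure is shattered, relaxation is exponentially slow, and annealing falls out of equilibrium.

## 1. Introduction

### 1.1 Setting

Let $\Sigma_N$ be the sphere of radius $\sqrt N$ in $\mathbb R^N$ or the cube $\{\pm1\}^N$. Let $\mu_0$ be its uniform probability measure and $R(x,y)=x\cdot y/N$ the overlap. Fix a nonzero polynomial $\xi(q)=\sum_{p=2}^{p_*}\gamma_p^2q^p$, and set
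$$H(x)=\sum_p\gamma_pN^{-(p-1)/2}\,J^{(p)}\cdot x^{\otimes p},\qquad \mu_\beta\propto e^{\beta H}\mu_0,$$
where the tensors $J^{(p)}$ have independent standard Gaussian entries.

Let $P_t^\beta$ be the semigroup of the usual dynamics. On the sphere this is Langevin dynamics, with generator $\Delta+\beta\nabla H\cdot\nabla$. On the cube it is Glauber dynamics, in which each spin is resampled at rate one.

With $\mathsf g\sim N(0,1)$, put
$$\psi(a)=\frac a{1+a}\ \ \text{(sphere)},\qquad \psi(a)=\mathbb E\tanh^2(a+\sqrt a\,\mathsf g)\ \ \text{(cube)}.$$
The dynamical threshold predicted in physics (see [CHS] for the sphere, and the references in [E] for the cube) is
$$\beta_d=\sup\{\beta:\ \psi(\beta^2\xi'(q))<q\ \text{ for all }q\in(0,1]\}.$$
For the pure spherical model $\xi=q^p$, this gives $\beta_d^2=(p-1)^{p-1}/(p(p-2)^{p-2})$. The static threshold on the sphere is given by $\beta_c^2=\inf_{0<q<1}(-q-\log(1-q))/\xi(q)$. For pure models with $p\ge3$, $\beta_d<\beta_c$.

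The conjectured picture is that local dynamics can sample for $\beta<\beta_d$, and that shattering stops them for $\beta>\beta_d$.

### 1.2 Previous results

*Sampling on the sphere.* Huang, Montanari and Pham [HMP], by algorithmic stochastic localization, and Huang, Mohanty, Rajaraman and Wu [HMRW], by simulated annealing, sample when $\beta^2\xi''(q)<(1-q)^{-2}$ on $[0,1)$. The resulting threshold $\beta_{SL}$ is strictly below $\beta_d$ for every pure model with $p\ge3$. It is a proven barrier for stochastic localization algorithms [HMP]. Whether annealing reaches $\beta_d$ is left open in [DHMR, §1.2].

*Sampling on the cube.* The Sherrington–Kirkpatrick model ($p=2$) was recently sampled up to its critical point [LSS, HLY, DHMR, O]. For $p\ge3$, total variation guarantees were known at sufficiently high temperature [ABXY, AJKPV]. Wasserstein guarantees were known in a range limited by stochastic localization [AMS2].

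*Shattering.* Following [BJ], El Alaoui, Montanari and Sellke [AMS] proved shattering and transport disorder chaos for pure spherical models with $p$ large and $C<\beta<\beta_c$. They conjectured both throughout $(\beta_d,\beta_c)$. El Alaoui [E] obtained $C\approx2.216$ as $p\to\infty$, whereas $\beta_d\to\sqrt e$. He also proved shattering from $(1+o_p(1))\beta_d$ for pure Ising models. Auffinger, El Alaoui and Sellke [AES] proved shattering just below any discontinuous static transition.

### 1.3 New results

Simulated annealing with $n$ stages of duration $t$ produces the laws
$$\nu_0=\mu_0,\qquad \nu_j=\nu_{j-1}P_t^{\beta_j},\qquad \beta_j=j\beta/n.$$

**Theorem 1.** On the sphere or the cube, let $\beta<\beta_d$ and $K>0$. There is $A=A(\xi,\beta,K)$ such that, for large $N$ and all $n,t\ge N^A$,
$$\mathbb E\max_{j\le n}\|\nu_j-\mu_{\beta_j}\|_{TV}\le N^{-K}.$$

On the sphere, the diffusion can be replaced by a Metropolis chain (§6).

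Theorem 1 follows from the fact that polynomial observables relax in polynomial time. Let $\Phi_k(x)=(x/\sqrt N)^{\otimes k}$, so that $\Phi_k(x)\cdot\Phi_k(y)=R(x,y)^k$. The variance of a vector means the sum of the variances of its coordinates.

**Theorem 2.** Under the same assumptions, there is $A$ such that, for large $N$,
$$\mathbb E\operatorname{Var}_{\mu_b}(P_t^b\Phi_k)\le N^{-K}\qquad\text{for all }b\in[0,\beta],\ k\ge1,\ t\ge N^A.$$

The next theorem is the converse on the sphere. It covers every pure model with $p\geq 3$.

**Theorem 3.** On the sphere, let $\beta_d<\beta<\beta_c$. Put $q_*=\sup\{q<1:\beta^2\xi'(q)>q/(1-q)\}$ and fix $q_0\in(0,q_*)$. There are $c,\sigma>0$ for which the following hold for large $N$.

**(a) Shattering.** With probability at least $1-e^{-cN}$, there are finitely many sets $\mathcal C_j$, at mutual distances at least $\sigma\sqrt N$, each inside a cap $\{R(\cdot,y_j)\ge q_0\}$, such that
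$$\max_j\mu_\beta(\mathcal C_j)\le e^{-cN},\qquad \mu_\beta\Big(\bigcup_j\mathcal C_j\Big)\ge1-e^{-cN}.$$
Each $\mathcal C_j$ carries a fraction at least $1-e^{-cN}$ of the mass of its $\sigma\sqrt N/3$-neighbourhood.

**(b) Plateau.** With probability at least $1-e^{-cN}$, $\operatorname{Var}_{\mu_\beta}(P^\beta_t\Phi_1)\ge q_0^2$ for all $t\le e^{cN}$.

**(c) Disorder chaos.** Let $\mu_\beta^\epsilon$ be the Gibbs measure of $(1-\epsilon)H+\sqrt{2\epsilon-\epsilon^2}\,H'$, with $H'$ an independent copy of $H$. For every small fixed $\epsilon>0$,
$$\liminf_N N^{-1/2}\,\mathbb EW_2(\mu_\beta,\mu_\beta^\epsilon)\ge\sigma.$$

**(d) Annealing leaves equilibrium.** For every small fixed $\epsilon>0$, the following holds with probability $1-o(1)$. Start from an exact sample of $\mu_\beta$. Run any nondecreasing schedule in $[\beta,\beta+\epsilon]$ with at most $e^{cN}$ stages, each of duration at most $e^{cN}$. The output law is at total variation distance $1-o(1)$ from $\mu_{\beta+\epsilon}$.

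Part (c) is the obstruction to stable sampling algorithms used in [AMS, AMS2].

We do not treat fixed-temperature dynamics from a uniform start, and we do not prove an exact converse on the cube. The exponent $A$ is not optimized.

### 1.4 Method

Earlier analyses of annealing in these models prove a weak Poincaré inequality, which controls all bounded observables. Annealing needs only the relaxation of one observable, the energy. This is in the spirit of the adiabatic theorem without a gap [AE] and of [GTC].

We measure the slow part of $\Phi_k$ by a resolvent of the generator, and derive cavity-type inequalities for it. At constant times they show that a plateau of the correlation function would violate $\beta<\beta_d$; compare [MS] for sparse models and [DS] for the sphere. Once the overlap is small, they become a contraction. Iterating the contraction $O(\log N)$ times gives any polynomial accuracy in polynomial time.

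## 2. The two main propositions

In §§2–6 we assume $\beta<\beta_d$. Fix $b\in[0,\beta]$ and put $\zeta=b^2\xi$. The function $\psi$ is continuous and increasing, and $\psi(a)=a+O(a^2)$. (On the cube, $\psi(a)$ is the second moment of the posterior mean of a random sign observed at signal-to-noise ratio $a$.) Hence
$$\zeta''(0)<1,\qquad \psi(\zeta'(q))<q\quad(0<q\le1).\tag{1}$$

**Close models.** Removing a spin changes the covariance slightly, so we allow perturbations. A *model* is a centered Gaussian field $U$ on $\Sigma_N$ with covariance $N\hat\zeta(R)$, where $\hat\zeta$ is a polynomial of degree at most $p_*$ with nonnegative coefficients. On the sphere we require $\hat\zeta(0)=\hat\zeta'(0)=0$.

A model is *$\iota$-close* if $N\ge1/\iota$ and the coefficients of $\hat\zeta-\zeta$ are at most $\iota$ in absolute value. "For close models" means for all $\iota$-close models, with $\iota$ small depending on the constants already chosen. The symbols $o(1)$ and $\limsup$ refer to $\iota\to0$.

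Write $U=\sum_p\lambda_p\,g^{(p)}\cdot x^{\otimes p}$, with $g$ standard Gaussian and $0\le\lambda_p\le CN^{-(p-1)/2}$. On the cube we use the Walsh expansion, so $g^{(p)}$ is indexed by strictly increasing tuples. Derivatives are Riemannian on the sphere. On the cube they are those of the multilinear extension.

Let $\mathcal K$ be the convex set on which every $g^{(p)}$ has injective norm at most $C_0\sqrt N$. On $\mathcal K$, everywhere on $\Sigma_N$,
$$|U|\le CN,\qquad|\nabla U|\le C\sqrt N,\qquad\|\nabla^2U\|_{op}\le C.\tag{2}$$

**The planted law.** Put
$$m=e^{U-N\hat\zeta(1)/2}\mu_0,\qquad Z=m(\Sigma_N),\qquad\mu=m/Z,\qquad d\mathbb P^*=Z\,d\mathbb P.$$
Thus $\mathbb E\int f\,dm=\mathbb E^*\int f\,d\mu$. Let $(X_t)$ be the stationary dynamics for $\mu$, with generator $L$ and semigroup $P_t$.

As in [AC, AMS], $X_0$ is uniform under $\mathbb P^*$. Given $X_0=x$, the field $U$ is $N\hat\zeta(R(x,\cdot))$ plus a field with the original law. Equivalently, $g$ is shifted by a vector of norm $\sqrt{N\hat\zeta(1)}$. For $C_0$ large, the usual net argument shows that $\mathcal K$ has probability at least $1-e^{-cN}$ under both $\mathbb P$ and $\mathbb P^*(\cdot\mid X_0=x)$.

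**Resolvents.** Write $(f,h)=\int f\cdot h\,dm$, $\|f\|^2=(f,f)$, $\mathcal E(f,h)=(f,-Lh)$ and $\mathcal E(f)=\mathcal E(f,f)$. Brackets $\langle\cdot\rangle$ denote averages under $\mu^{\otimes2}$. For $T>0$ let
$$G=(1-TL)^{-1}=\int_0^\infty e^{-u}P_{uT}\,du,\qquad\bar Gf=Gf-\mu(f).$$
Both are positive semidefinite contractions, and they decrease in $T$. Also $P_T\preceq G$, and
$$(f,Gf)=\sup_u\{2(f,u)-\|u\|^2-T\mathcal E(u)\}=\|Gf\|^2+T\mathcal E(Gf).\tag{3}$$
Define
$$c_k(t)=\mathbb E(\Phi_k,P_t\Phi_k)=\mathbb E^*R(X_0,X_t)^k,\qquad\delta_k(T)=\mathbb E(\Phi_k,\bar G\Phi_k).$$
These functions are nonnegative and nonincreasing, and $\delta_0=0$.

**Lemma 4.** For fixed $t,\epsilon>0$ there is $c>0$ such that, for close models,
$$\mathbb P^*\big(|R(X_0,X_t)-c_1(t)|>\epsilon\big)\le e^{-c\sqrt N}.$$

**Proposition A (no plateau).** Let $\bar c(t)=\limsup c_1(t)$. Then $\bar c(t)\to0$ as $t\to\infty$.

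These two statements imply that, for each $r\in(0,1)$, there are $s,c>0$ such that for close models
$$\mathbb P^*\big(|R(X_0,X_{2s})|>r/2\big)\le e^{-c\sqrt N},\tag{4}$$
$$\delta_k(T)\le r^k+2s/T+e^{-c\sqrt N}\quad(k\ge1),\tag{5}$$
$$\mathbb E^*\langle 1\{|R|>r\}\rangle\le e^{-c\sqrt N}.\tag{6}$$
Indeed, (4) is immediate and gives $c_k(2s)\le(r/2)^k+e^{-c\sqrt N}$. Then (5) follows from $\delta_k(T)\le\int_0^\infty e^{-u}c_k(uT)\,du$. For (6), use $\mathbb E^*\langle R^k\rangle\le c_k(2s)$ and Markov's inequality, with $k$ an even integer near a small multiple of $\sqrt N$.

On the cube, the *cavity model* is the field $U^\circ(\rho)=\frac12(U(1,\rho)+U(-1,\rho))$ on $N-1$ spins. Its polynomial differs from $\hat\zeta$ by $O(1/N)$ in each coefficient (see §5). On the sphere, the cavity model means the model itself. A circle marks its quantities. Put $\varepsilon_N=e^{-\log^2N}$.

**Proposition B (contraction).** There are $r,\theta\in(0,1)$ and $C_*\ge1$ such that the following holds for close models, all $T\ge C_*$, and all $D,E\ge0$. If
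$$\delta_j^\circ(T/C_*)\le Dr^j+E\quad\text{for all }j\ge1,$$
then
$$\delta_k(T)\le\theta Dr^k+C_*(E+1/T+\varepsilon_N)\quad\text{for all }k\ge1.$$

We will take $r\le1/e$. By (5), it then suffices to prove Proposition B for $k\le\log^2N$.

**Corollary 5.** For every $K$ there is $A$ such that, for large $N$, the field $U=bH$ satisfies $\delta_k(N^A)\le N^{-K}$ for all $k\ge1$ and $b\in[0,\beta]$.

*Proof.* Pass to the cavity model $n=\lceil A_1\log N\rceil$ times. The coefficients move by $O(n/N)$, so all these models are close. Start from (5) for the last one, with $D=1$ and time $T/C_*^n$, and apply Proposition B $n$ times. This gives
$$\delta_k(T)\le\theta^n+C(2C_*)^n\big(C_*^n/T+\varepsilon_{N-n}\big).$$
Choose $A_1$ large, and then $T=N^A$ with $A$ large. The bound is uniform in a neighbourhood of each $b$, and $[0,\beta]$ is compact. ∎

## 3. Proof of Lemma 4

We first show that, on $\mathcal K$,
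$$\sup|\nabla P_tf|\le e^{Ct}\sup|\nabla f|.\tag{7}$$
On the sphere this is the Bakry–Émery gradient bound, by (2).

On the cube we use a discrete Bochner computation (compare [W]). Put $a_i=\tanh\partial_iU$. Then $Lf=\sum_i(a_i-x_i)\partial_if$, and spin $i$ flips at rate $\omega_i=(1-x_ia_i)/2$. Let $M_{ji}=\partial_ja_i$. Taylor's formula and (2) give
$$M_{ji}=(1-a_i^2)\,\partial_{ij}U+O\big((\partial_{ij}U)^2\big),\qquad|M_{ji}|\le C\omega_i|\partial_{ij}U|.$$
The rows of $\nabla^2U$ have bounded Euclidean norm. Therefore $\|M\|_{op}\le C$ and $\sum_iM_{ji}^2/\omega_i\le C$ for each $j$.

For $v=\nabla P_tf$, the discrete product rule gives
$$(\partial_t-L)v_j=-v_j+\sum_iM_{ji}(v_i-2x_j\partial_iv_j).$$
Also $L(v_j^2)-2v_jLv_j=4\sum_i\omega_i(\partial_iv_j)^2$. Completing the square in $\partial_iv_j$, we obtain
$$(\partial_t-L)|v|^2\le2v^{\mathsf T}Mv+\sum_jv_j^2\sum_iM_{ji}^2/\omega_i\le C|v|^2.$$
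The maximum principle proves (7).

Now condition on $X_0=x$. By symmetry, the law of $R(X_0,X_t)$ does not depend on $x$. Let $f=R(x,\cdot)$, so that $|\nabla f|\le N^{-1/2}$.

For $g\in\mathcal K$, (7) shows that the martingale $P_{t-u}f(X_u)$ has jumps at most $C_tN^{-1/2}$ and predictable quadratic variation at most $C_t/N$. By Freedman's inequality, $|f(X_t)-P_tf(x)|\le\epsilon/3$ except with probability $e^{-c\sqrt N}$.

A unit change of $g$ changes $U$ by a function $h$ with $|\nabla h|\le C$. The corresponding derivative of the generator satisfies $|\dot Lu|\le|\nabla h||\nabla u|$. Duhamel's formula and (7) show that $g\mapsto P_tf(x)$ is $C_tN^{-1/2}$-Lipschitz on the convex set $\mathcal K$. Extend this function with the same Lipschitz constant and apply Gaussian concentration.

Thus $f(X_t)$ concentrates at the claimed rate around a deterministic number. Since $|f|\le1$, that number is $c_1(t)+o(1)$. ∎

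## 4. Propositions A and B on the sphere

### 4.1 An exact identity

For a function $F(x,y)$, write $\pi(F)=\mathbb E\iint F(x,y)\,m(dx)\,G(x,dy)$. Define $\bar\pi$ in the same way from $\bar G$, so that $\bar\pi(R^k)=\delta_k$. Let
$$\Psi(x,y)=R(x,y)^{k-1}\,y\cdot\nabla U(x)/N.$$
We have $\Delta_xR=-\frac{N-1}NR$, $|\nabla_xR|^2=(1-R^2)/N$ and $TLG=G-1$. Applying $L$ to $R^k/k$ therefore gives
$$\frac{N+k-2}N\,\pi(R^k)-\frac{k-1}N\,\pi(R^{k-2})=\pi(\Psi)+\frac{\pi(1-R^k)}{kT}.\tag{8}$$
The second term is absent when $k=1$. Since $\int Lf\,dm=0$, (8) also holds with $\bar\pi$ in place of $\pi$ in every term but the last.

We evaluate $\pi(\Psi)$ by Gaussian integration by parts. Here $\mathcal E(u)=\int|\nabla u|^2dm$. Differentiating (3) and polarizing shows that, for fixed $f_1,f_2$, the derivative of $(f_1,Gf_2)$ along $U+\epsilon h$ is
$$\int h\,\big[f_1\,Gf_2+f_2\,Gf_1-Gf_1\,Gf_2-T\,\nabla Gf_1\cdot\nabla Gf_2\big]\,dm.\tag{9}$$
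For $(f_1,\bar Gf_2)$, the same formula holds with $f_i-\mu(f_i)$ in place of $f_i$. The derivatives of the centering constants contribute nothing, because they multiply functions of mean zero. By (3), these derivatives are bounded by $C\|h\|_\infty\|f_1\|_\infty\|f_2\|_\infty Z$, which justifies integration by parts.

The covariance of $\Psi(x,y)$ and $U(z)$ is
$$\Theta(x,y,z)=R_{xy}^{k-1}\,\hat\zeta'(R_{xz})\,(R_{yz}-R_{xy}R_{xz}).$$
Expanding $\hat\zeta'$ into monomials, we can write
$$\Theta=\sum_{p=2}^{p_*}\ \sum_{i\in\{k+p-2,\,k+p\}}B_{p,i}\big(\Phi_i(x),\Phi_k(y),\Phi_p(z)\big).$$
Each trilinear form $B_{p,i}$ is a bounded constant times the trace of a product of three matrices, obtained by reshaping its arguments. So $|B_{p,i}(X,Y,W)|\le C|X||Y||W|$, uniformly in $k$.

The only term with $i=k$ is $B_{2,k}$, and it has a sign. For a symmetric tensor $X$, let $X[z]$ be its contraction with $z$ in one index. Then
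$$B_{2,k}(X,X,\Phi_2(z))=\hat\zeta''(0)\,|X[z]|^2/N\ge0.\tag{10}$$

Since $\Theta(z,y,z)=0$ and $\Theta(x,z,z)=R^{k-1}\hat\zeta'(R)(1-R^2)$, integration by parts and (9) give
$$\begin{aligned}\pi(\Psi)={}&\pi\big(R^{k-1}\hat\zeta'(R)(1-R^2)\big)\\&-\sum_{p,i}\mathbb E\int\big[B_{p,i}(G\Phi_i,G\Phi_k,\Phi_p)+T\,B_{p,i}(\nabla G\Phi_i,\nabla G\Phi_k,\Phi_p)\big]dm,\end{aligned}\tag{11}$$
where the two gradient indices are contracted.

The identity for $\bar\pi(\Psi)$ has $\bar\pi,\bar G$ in place of $\pi,G$, and has two more terms inside the bracket:
$$B_{p,i}(\mu(\Phi_i),\bar G\Phi_k,\Phi_p)+B_{p,i}(\bar G\Phi_i,\mu(\Phi_k),\Phi_p).\tag{12}$$

### 4.2 Proof of Proposition A

Suppose the proposition fails. By monotonicity and Helly's selection theorem, there is a sequence of models with $\iota\to0$ along which $c_1(t)\to C(t)$ for every $t$, where $C(t)\downarrow q>0$. By Lemma 4, $R(X_0,X_t)\to C(t)$ in probability.

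Take $k=1$ in (8) and (11). Pass to the limit along the sequence, and then let $T\to\infty$. There are three kinds of terms.

- Under $\pi$, the overlap tends to $q$.
- The first terms in the bracket sum to the mean of $\Theta(x,y,z)$, where $z\sim\mu$ and $x,y$ are independent with law $G(z,\cdot)$. By reversibility these are three points of one stationary trajectory, so all three overlaps tend to $q$.
- The gradient terms vanish by Cauchy–Schwarz, because $T\,\mathbb E\,\mathcal E(G\Phi_i)=\mathbb E(\Phi_i,(G-G^2)\Phi_i)\to q^i-q^i=0$.

We obtain
$$q=\zeta'(q)(1-q^2)-\zeta'(q)(q-q^2)=\zeta'(q)(1-q).$$
This says $q=\psi(\zeta'(q))$, which contradicts (1). ∎

### 4.3 Proof of Proposition B

We use the barred forms of (8) and (11), and bound the right side from above.

The first term of (11) is at most $\bar\pi(R^{k-1}\hat\zeta'(R))$, since every $\delta_j\ge0$. The bracket displayed in (11) can be dropped when $i=k$, by (10). When $i>k$, its expected integral is at most $C\sqrt{\delta_i\delta_k}$ in absolute value, by (3).

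In (12), move one factor $\bar G^{1/2}$ onto $\Phi_p$ by self-adjointness, and use
$$|\mu(\Phi_j)|=\langle R^j\rangle^{1/2}\le r^{k/2}+\langle1\{|R|>r\}\rangle^{1/2}\qquad(j\ge k).$$
Together with (6), this yields
$$\begin{aligned}\Big(1-\frac1N\Big)\delta_k\le{}&\frac{k-1}N\delta_{k-2}+\bar\pi\big(R^{k-1}\hat\zeta'(R)\big)+C\sum_{i=k+1}^{k+p_*}\sqrt{\delta_i\delta_k}\\&+Cr^{k/2}\sum_{i=k}^{k+p_*}\sum_{p=2}^{p_*}\sqrt{\delta_i\delta_p}+\frac2T+Ce^{-c\sqrt N},\end{aligned}$$
with $C$ independent of $k$ and $r$.

By hypothesis and monotonicity, $\delta_j(T)\le Dr^j+E$. Insert this, using
$$\sqrt{\delta_i\delta_k}\le r^{1/2}\delta_k+r^{-1/2}\delta_i,\qquad r^{k/2}\sqrt{\delta_i\delta_p}\le r\delta_i+r^{k-1}\delta_p.$$
For $k\le\log^2N$ we get
$$\delta_k\le\Big(\frac{\zeta'(r)}r+C\sqrt r+o(1)\Big)Dr^k+C_r(E+1/T+\varepsilon_N).$$
As $r\to0$, $\zeta'(r)/r+C\sqrt r\to\zeta''(0)<1$. Choosing $r$ small finishes the proof. ∎

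## 5. Propositions A and B on the cube

### 5.1 Removing one spin

Write $x=(\tau,\rho)$ and $U=U^\circ(\rho)+\tau z(\rho)$. The Gaussian fields $U^\circ$ and $z$ are independent. Their covariances are
$$\tfrac N2\big[\hat\zeta(u+1/N)\pm\hat\zeta(u-1/N)\big],\qquad u=\rho\cdot\rho'/N,$$
with $+$ for $U^\circ$ and $-$ for $z$. So $U^\circ$ is a model whose coefficients have changed by $O(1/N)$. The covariance of $z$ is $\kappa(R)$, where $R=\rho\cdot\rho'/(N-1)$. The polynomial $\kappa$ has nonnegative coefficients, and $\kappa=\zeta'+o(1)$.

Put
$$w_0=e^{-\kappa(1)/2}\cosh z,\qquad w_1=e^{-\kappa(1)/2}\sinh z.$$
The $\rho$-marginal of $m$ is $w_0m^\circ$, and $w_0\ge c>0$. Averaging over $z$ alone,
$$\mathbb E_zw_0=1,\qquad\mathbb E_zw_0(\rho)w_0(\rho')=\cosh\kappa(R),\qquad\mathbb E_zw_1(\rho)w_1(\rho')=\sinh\kappa(R).$$

Fix $\eta\in(0,1)$ and $s>0$. Set $T^\circ=T/(4C_1)$, where $C_1$ is the constant in (13) below. Define
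$$W=\frac{P_s^\circ(w_0\wedge\eta^{-1})}{1+\eta},\qquad Q(F)=\sup_v\Big\{2(F,v)_\circ-\int W|v|^2dm^\circ-T^\circ\mathcal E^\circ(v)\Big\}.$$
Then $W\ge c>0$, and $Q$ is a nonnegative quadratic form. In this section, constants written $C$ do not depend on $\eta$, $s$ or $r$.

**Lemma 6.** Let $f$ be vector-valued with $|f|\le2$, and put $F=w_0\,\mu(f\mid\rho)$. If $T^\circ\ge2s/\eta^2$, then on $\mathcal K$
$$(f,Gf)\le Q(F)+8Z/T.$$

*Proof.* For a test function $u$, put $\bar u=\mu(u\mid\rho)$. The definition of Glauber dynamics gives $\|u-\bar u\|^2\le\mathcal E(u)$. We claim that
$$\mathcal E^\circ(\bar u)\le C_1\mathcal E(u).\tag{13}$$

Let $p_\tau(\rho)=(1+\tau\tanh z(\rho))/2$, and let $\rho^j$ be $\rho$ with spin $j$ flipped. Then
$$\begin{aligned}\bar u(\rho^j)-\bar u(\rho)={}&\sum_\tau p_\tau(\rho^j)\,[u(\tau,\rho^j)-u(\tau,\rho)]\\&+[p_+(\rho^j)-p_+(\rho)]\,[u(1,\rho)-u(-1,\rho)].\end{aligned}$$
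By (2), $\sum_j(\partial_jz)^2\le C$. Consequently
$$p_\tau(\rho^j)\le Cp_\tau(\rho),\qquad|p_+(\rho^j)-p_+(\rho)|\le C\,p_+(\rho)p_-(\rho)\,|\partial_jz|,\qquad\omega_j^\circ(\rho)\le C\omega_j(\tau,\rho).$$
Also $p_\tau(\rho)\,m^\circ(\rho)\le C\,m(\tau,\rho)$.

Square the formula for $\bar u(\rho^j)-\bar u(\rho)$, multiply by $\omega_j^\circ m^\circ$, and sum over $j$ and $\rho$. The first part contributes at most $C\mathcal E(u)$. The second contributes at most $C\|u-\bar u\|^2$. This proves (13).

Next, along the stationary cavity dynamics,
$$|v(X_0)|^2\le(1+\eta)|v(X_s)|^2+(1+\eta^{-1})|v(X_s)-v(X_0)|^2.$$
Multiply by $(w_0\wedge\eta^{-1})(X_s)$ and integrate with initial measure $m^\circ$. The squared increment has integral at most $2s\,\mathcal E^\circ(v)$. Taking $v=\bar u$ gives
$$\int W|\bar u|^2dm^\circ\le\int w_0|\bar u|^2dm^\circ+2s\eta^{-2}\mathcal E^\circ(\bar u)\le\|u\|^2+T^\circ\mathcal E^\circ(\bar u).$$
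Finally,
$$2(f,u)=2(F,\bar u)_\circ+2(f,u-\bar u)\le2(F,\bar u)_\circ+8Z/T+\tfrac T2\mathcal E(u).$$
Insert the last two bounds into (3), and use $\frac T2\mathcal E(u)\ge2T^\circ\mathcal E^\circ(\bar u)$. ∎

Off $\mathcal K$ we use $(f,Gf)\le4Z$. Therefore, even when $f$ depends on the disorder,
$$\mathbb E(f,Gf)\le\mathbb EQ(F)+8/T+4e^{-cN}.\tag{14}$$

### 5.2 Proof of Proposition A

By symmetry, $c_1(T)\le\mathbb E(\tau,G\tau)$. For $f=\tau$ we have $F=w_1$. The spectral theorem gives $\|v-P_s^\circ v\|_\circ^2\le s\,\mathcal E^\circ(v)$, and hence
$$Q(w_1)\le\int\frac{(P_s^\circ w_1)^2}W\,dm^\circ+\frac s{T^\circ}\|w_1\|_\circ^2.$$
Since $0\le w_0-w_0\wedge\eta^{-1}\le\eta w_0^2$, replacing $W$ by $P_s^\circ w_0$ changes the expectation by at most $C\eta$.

Let $\nu=P_s^\circ(\rho,\cdot)$ with $\rho\sim\mu^\circ$, and let $q=c_1^\circ(2s)$. Two independent samples from $\nu$ have the law of $(X_0,X_{2s})$. By Lemma 4, $\iint|R-q|\,d\nu\,d\nu\to0$ in mean under the planted cavity law.

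Given the cavity disorder and $\rho$, the variable $\bar z=\nu(z)$ is Gaussian with variance $a=\iint\kappa(R)\,d\nu\,d\nu$. Moreover
$$\mathbb E_z\big(\nu(e^{\pm z-\kappa(1)/2})-e^{\pm\bar z-a/2}\big)^2=\iint e^{\kappa(R)}d\nu\,d\nu-2\int e^{\int\kappa(R)d\nu}d\nu+e^a.$$
Both this expression and $a-\zeta'(q)$ tend to zero in mean. The function $(u,v)\mapsto(u-v)^2/(u+v)$ is Lipschitz on the positive quadrant, and
$$e^{-a/2}\,\mathbb E_z\frac{\sinh^2\bar z}{\cosh\bar z}=\psi(a).$$
It follows that
$$\mathbb E\int\frac{(P_s^\circ w_1)^2}{P_s^\circ w_0}\,dm^\circ=\psi(\zeta'(q))+o(1).$$

Thus (14) gives, for large $T$,
$$\bar c(T)\le\psi\big(\zeta'(\bar c(2s))\big)+C\eta+C(1+s)/T.$$
Let $T\to\infty$, then $\eta\to0$, then $s\to\infty$. The limit $q_\infty$ of $\bar c$ satisfies $q_\infty\le\psi(\zeta'(q_\infty))$. By (1), $q_\infty=0$. ∎

### 5.3 Proof of Proposition B

Given $\eta$, choose $s$ from (4) with $\eta$ in place of $r$. Take $C_*\ge4C_1$ large enough for Lemma 6 to apply. Below, $G^\circ$ is the cavity resolvent at time $T^\circ$.

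For a power series $\varphi(q)=\sum\varphi_jq^j$ with nonnegative coefficients, the hypothesis gives
$$\delta^\circ[\varphi]:=\sum_j\varphi_j\delta_j^\circ(T^\circ)\le D\big(\varphi(r)-\varphi(0)\big)+E\varphi(1).\tag{15}$$

Let $k\le\log^2N$, $\phi=\Phi_{k-1}^\circ(\rho)$, and $\ell=\mu(\tau\phi)=\mu^\circ(w_1\phi)/\mu^\circ(w_0)$. Apply (14) to $f=\tau\phi-\ell$. The corresponding $F$ is $F_1-\ell F_0$, where
$$F_1=w_1\phi-\mu^\circ(w_1\phi),\qquad F_0=w_0-\mu^\circ(w_0).$$
Since $Q$ is a nonnegative quadratic form,
$$Q(F)\le(1+\eta)Q(F_1)+2\eta^{-1}|\ell|^2Q(F_0).\tag{16}$$
Use $(F_i,v)_\circ=(G^\circ F_i,v)_\circ+T^\circ\mathcal E^\circ(G^\circ F_i,v)$ in the definition of $Q$, complete the two squares, and apply (3). This gives
$$Q(F_i)\le(F_i,G^\circ F_i)_\circ+\int|G^\circ F_i|^2\Big(\frac1W-1\Big)dm^\circ\le C\,(F_i,G^\circ F_i)_\circ.\tag{17}$$

We need fourth moments in $z$. Let $w_i^*$ be defined like $w_i$, with $\sqrt3z$ and $3\kappa$ in place of $z$ and $\kappa$. The Ornstein–Uhlenbeck operator with correlation $1/\sqrt3$ maps $w_i^*$ to $w_i$. By Gaussian hypercontractivity, every linear map $\mathcal A$ into a Hilbert space that does not depend on $z$ satisfies
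$$\big(\mathbb E_z|\mathcal Aw_i|^4\big)^{1/2}\le\mathbb E_z|\mathcal Aw_i^*|^2.\tag{18}$$

*The term $Q(F_1)$.* We have $\mathbb E(F_1,G^\circ F_1)_\circ=\delta^\circ[q^{k-1}\sinh\kappa]$. With $\nu=P_s^\circ(\rho,\cdot)$,
$$\mathbb E_z(P_s^\circ w_0-1)^2=\iint(\cosh\kappa(R)-1)\,d\nu\,d\nu.$$
For close models this implies
$$\big(\mathbb E_z(1/W-1)^2\big)^{1/2}\le C\eta+C\,\nu^{\otimes2}(|R|>\eta)^{1/2}.$$
Apply Cauchy–Schwarz in $z$ to the integrand in (17), and then (18). The quantity $\mathbb E_z|\bar G^\circ(w_1^*\phi)|^2$ is bounded pointwise by $C$. Its expected integral is at most $\delta^\circ[q^{k-1}\sinh3\kappa]$, because $(\bar G^\circ)^2\preceq\bar G^\circ$. By (4),
$$\mathbb EQ(F_1)\le\delta^\circ[q^{k-1}\sinh\kappa]+C\eta\,\delta^\circ[q^{k-1}\sinh3\kappa]+Ce^{-c\sqrt N}.\tag{19}$$

*The term $|\ell|^2Q(F_0)$.* Since $\mu^\circ(w_0)\ge c$, (18) gives
$$(\mathbb E_z|\ell|^4)^{1/2}\le C\langle R^{k-1}\sinh3\kappa(R)\rangle_\circ\le Cr^{k-1}\sinh3\kappa(r)+C\langle1\{|R|>r\}\rangle_\circ.$$
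Apply (18) also with $\mathcal A=(\bar G^\circ)^{1/2}$. Then Cauchy–Schwarz, (17) and (6) give
$$\mathbb E\,|\ell|^2Q(F_0)\le Cr^{k-1}\sinh(3\kappa(r))\;\delta^\circ[\cosh3\kappa]+Ce^{-c\sqrt N}.\tag{20}$$

Combining (14)–(16), (19) and (20),
$$\mathbb E(\tau\phi,\bar G\,\tau\phi)\le\theta_0Dr^k+C_{\eta,r}(E+1/T+\varepsilon_N),\tag{21}$$
where
$$\theta_0=(1+\eta)\frac{\sinh\kappa(r)}r+C\,\frac{\sinh3\kappa(r)}r\Big(\eta+\frac{\cosh3\kappa(r)-1}\eta\Big).$$
As $\iota\to0$ and then $r\to0$, $\theta_0$ tends to a limit at most $\zeta''(0)(1+C\eta)$. Choose $\eta$ small and then $r$ small. Then $\theta_0$ is bounded away from $1$ for close models.

It remains to pass to $\delta_k$. Let $d_j=\mathbb E(x_I,\bar Gx_I)\ge0$, where $x_I=\prod_{i\in I}x_i$ and $|I|=j$. Note that $d_0=0$. The left side of (21) is an average of such terms, and a fraction $1-O(k^2/N)$ of them equal $d_k$. So $d_k$ obeys (21) up to a factor $1+o(1)$.

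Finally, $\delta_k=\mathbb E\,d_{|S|}$, where $S$ is the set of indices occurring an odd number of times among $k$ independent uniform indices. Each new index changes $|S|$ by $\pm1$, and decreases it with probability at most $k/N$. Hence
$$\mathbb E\,r^{|S|}\le\big(r+k/(Nr)\big)^k=(1+o(1))\,r^k.$$
The proposition follows. ∎

## 6. Proofs of Theorems 1 and 2

To return from $\mathbb P^*$ to $\mathbb P$, we need a lower tail bound for $Z$. The last step of its proof is a convexity argument of Talagrand [T1].

**Lemma 7.** For $U=bH$, uniformly in $b\le\beta$, we have $\mathbb P(\log Z<-u)\le Ce^{-cu^2}$ for all $u\geq0$.

*Proof.* Since $\beta^2\xi''(0)<1$, there are $r,a>0$ and $\vartheta<1$ such that $b^2\xi(q)+aq^2\le\vartheta q^2/2$ for $|q|\le r$ and $b\le\beta$. Let $Y=\langle e^{aNR^2}1\{|R|\le r\}\rangle$. Under $\mu_0^{\otimes2}$ the variable $\sqrt NR$ is $1$-subgaussian, so
$$\mathbb E^*[ZY]=\int_{|R|\le r}e^{Nb^2\xi(R)+aNR^2}\,d\mu_0^{\otimes2}\le(1-\vartheta)^{-1/2}.$$
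Jensen's inequality gives
$$aN\langle R^21\{|R|\le r\}\rangle\le\log(1+Y)\le ZY+1/Z.$$
We have $\mathbb E^*[1/Z]=1$, and (6) is uniform in $b$ by compactness. Therefore $\mathbb E^*\langle NR^2\rangle\le C$.

Gaussian integration by parts gives
$$\frac d{d(b^2)}\,\mathbb E[Z\log Z]=\frac N2\,\mathbb E^*\langle\xi(R)\rangle\le C.$$
Since $z\log z\ge-1/e$, it follows that $\mathbb E^*|\log Z|\le C$.

For large $C'$, the set $S=\{|\log Z|\le C',\ \langle NR^2\rangle\le C'\}$ thus has $\mathbb P^*(S)\ge1/2$. Hence $\mathbb P(S)\ge e^{-C'}/2$. The function $\log Z$ is convex in $g$, and its squared gradient $Nb^2\langle\xi(R)\rangle$ is bounded on $S$. So $\log Z(g)\ge-C-C\operatorname{dist}(g,S)$. Gaussian concentration for $\operatorname{dist}(g,S)$ finishes the proof. ∎

**Proof of Theorem 2.** Let $V=\operatorname{Var}_{\mu_b}(P_t^b\Phi_k)\in[0,1]$. By the spectral theorem, $\mathbb E^*V\le\delta_k(t)$. Therefore
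$$\mathbb EV\le N\delta_k(t)+\mathbb P(Z<1/N).$$
Apply Corollary 5 and Lemma 7. ∎

**Proof of Theorem 1.** Outside an event of probability $e^{-cN}$, we have $\sup|H|\le CN$ and $|J^{(p)}|\le2N^{p/2}$ for all $p$. For $n\ge N$ it follows that
$$\frac{d\mu_{\beta_{j-1}}}{d\mu_{\beta_j}}=1-\frac\beta n\big(H-\mu_{\beta_j}(H)\big)+O(N^2/n^2).$$
By reversibility,
$$\|\mu_{\beta_{j-1}}P_t^{\beta_j}-\mu_{\beta_j}\|_{TV}\le\frac\beta n\operatorname{Var}_{\mu_{\beta_j}}(P_t^{\beta_j}H)^{1/2}+\frac{CN^2}{n^2}.$$
Markov kernels contract total variation, so these errors add. Since $H=\sqrt N\sum_p\gamma_pJ^{(p)}\cdot\Phi_p$,
$$\mathbb E\max_j\|\nu_j-\mu_{\beta_j}\|_{TV}\le CN^{(p_*+1)/2}\sup_{b\le\beta,\ p\le p_*}\big(\mathbb E\operatorname{Var}_{\mu_b}(P_t^b\Phi_p)\big)^{1/2}+\frac{CN^2}n+e^{-cN}.$$
Theorem 2, with a larger value of $K$, completes the proof. ∎

**A discrete algorithm on the sphere.** Consider the rate-one Metropolis chain whose proposal is uniform on the cap $\{y:|y-x|\le1/N\}$. Let $\mathcal E^M$ be its Dirichlet form.

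Let $\bar u(x)$ be the average of $u$ against the probability kernel proportional to $(N^{-2}-|x-y|^2)_+$. Relative to the proposal, this kernel has density at most $CN$ and gradient at most $CN^2$. On $\mathcal K$, $U$ varies by $O(1)$ on each cap. Hence
$$\|u-\bar u\|^2+\mathcal E(\bar u)\le CN^4\mathcal E^M(u).$$
By (3), for $T\ge1$, the Metropolis resolvent at time $C'N^4T$ satisfies
$$(f,G^Mf)\le2(f,Gf)+\|f\|^2/T.$$
Apply this to $f=\Phi_k-\mu(\Phi_k)$. Then Corollary 5, and with it Theorems 1 and 2, holds for this chain. The resulting algorithm uses polynomially many evaluations of $H$.

## 7. Proof of Theorem 3

In this section $\zeta=\beta^2\xi$, $U=\beta H$ and $\mu=\mu_\beta$.

### 7.1 The Franz–Parisi potential at $q_*$

We use the Crisanti–Sommers formula [T2, C]. Let $\chi$ be a polynomial with nonnegative coefficients and $\chi(0)=0$. The limiting free energy $F(\chi)$ of the spherical field with covariance $N\chi(R)$ is the infimum of the convex functional
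$$\mathcal P(\alpha)=\frac12\Big[\int_0^1\chi'(u)\alpha(u)\,du+\int_0^{\hat q}\frac{du}{\int_u^1\alpha}+\log(1-\hat q)\Big].$$
The infimum is over distribution functions $\alpha$ on $[0,1]$ with $\alpha(\hat q)=1$ for some $\hat q<1$.

At inverse temperatures below $\beta_c$, this formula gives $N^{-1}\mathbb E\log Z\to0$ [AMS, Appendix A]. By concentration of $\log Z$, events involving $(H,X_0)$ that are exponentially unlikely under $\mathbb P^*$ are then exponentially unlikely under $\mathbb P$.

We now follow [AMS, §3.2]. Under $\mathbb P^*$, given $X_0=x$, the restriction of $U$ to the slice $R(x,\cdot)=q$ is a sum of three terms: $N\zeta(q)$, a Gaussian constant of variance $O(N)$, and a spherical field with polynomial
$$\chi_q(u)=\zeta(q^2+(1-q^2)u)-\zeta(q^2).$$
Discretize $q$ using (2), apply Gaussian concentration, and transfer to $\mathbb P$. For $x\sim\mu$ and any nondegenerate interval $I\subset[0,1]$, this gives
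$$\frac1N\log\mu\{y:R(x,y)\in I\}\longrightarrow\sup_I\mathcal F,\tag{22}$$
with exponentially small probability of any fixed deviation. Here
$$\mathcal F(q)=F(\chi_q)+\zeta(q)+\tfrac12\log(1-q^2)-\tfrac12\zeta(1).$$

**Lemma 8.** Let $\mathcal F_0(q)=\frac12[\zeta(q)+q+\log(1-q)]$. Then $\mathcal F\le\mathcal F_0$ on $[0,1)$, with equality at $q_*$.

*Proof.* The inequality, as in [AMS], comes from the trial function $\alpha_0=1_{[t,1]}$ with $t=q/(1+q)$.

Now take $q=q_*$. The derivative of $\mathcal P$ at $\alpha_0$ towards $\alpha$ is $\frac12\int(\alpha-\alpha_0)\Gamma$, where
$$\Gamma(u)=\chi_q'(u)-\int_0^u\frac{dv}{(1-\max(v,t))^2}.$$
We have $\alpha-\alpha_0\ge0$ on $[0,t)$ and $\alpha-\alpha_0\le0$ on $[t,1]$. By convexity, it suffices to show that $\Gamma$ has the same signs.

Put $r=q^2+(1-q^2)u$, so that $u=t$ corresponds to $r=q$. Direct computation gives
$$\frac{\Gamma(u)}{1-q^2}=\begin{cases}\zeta'(r)-\dfrac{r-q^2}{(1-q)^2},&r\le q,\\[2mm]\zeta'(r)-\dfrac r{1-r},&r\ge q.\end{cases}$$
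By the definition of $q_*$, the second expression is nonpositive and vanishes at $r=q$. In particular, $\zeta''(q)\le(1-q)^{-2}$. The first expression is therefore convex in $r$, zero at $q$, and has nonpositive derivative there. So it is nonnegative for $r\le q$. ∎

The nonzero polynomial $(1-q)\zeta'(q)-q$ is positive just to the left of $q_*$. We can therefore choose $q_0<q_1<q_2<q_*$ with $\mathcal F_0$ strictly increasing on $[q_1,q_*]$. Lemma 8 gives $\sup_{[q_1,q_2]}\mathcal F<\mathcal F(q_*)$. Also $\mathcal F_0<0$ on $(0,1)$, since $\beta<\beta_c$.

Define
$$\varrho(x)=\mu\big(R(x,\cdot)<q_2\ \big|\ R(x,\cdot)\ge q_1\big).$$
By (22), for every fixed $a>0$,
$$\mathbb E\,\mu(\varrho)\le e^{-cN},\qquad\mathbb E\langle1\{R\ge a\}\rangle\le e^{-c_aN}.\tag{23}$$

### 7.2 Consequences

**(a)** Shattering is deduced from a gap of this kind in [AMS, AES]. We give a short argument by random ball carving, as in [CKR]. Draw $y_1,y_2,\dots$ independently from $\mu$, and set
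$$\mathcal C_j=\{x:\ R(x,y_j)\ge q_2,\ \ R(x,y_i)<q_1\text{ for all }i<j\}.$$
These sets are at mutual distances at least $\sigma\sqrt N$, where $\sigma=q_2-q_1$. A point $x$ is left uncovered with probability exactly $\varrho(x)$. By (23) and Markov's inequality, with exponentially high probability finitely many of the sets cover all but mass $e^{-c'N}$.

Two independent samples from $\mu(\cdot\mid\mathcal C_j)$ have mean overlap at least $q_2^2$. Hence
$$\tfrac12q_2^2\,\mu(\mathcal C_j)^2\le\langle1\{R\ge q_2^2/2\}\rangle,$$
and the right side is exponentially small by (23).

The $\sigma\sqrt N/3$-neighbourhoods of the clusters are disjoint, and they add only uncovered points. Discard every cluster whose neighbourhood adds more than $e^{-c'N/2}\mu(\mathcal C_j)$. The discarded mass is at most $e^{-c'N/2}$. This proves (a).

**(b)** Put
$$u(x)=\sum_j\Big(1-\frac{3\operatorname{dist}(x,\mathcal C_j)}{\sigma\sqrt N}\Big)_+\frac{y_j}{\sqrt N}.$$
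Then $|u|\le1$, $\mu(\Phi_1\cdot u)\ge q_2-o(1)$, and $\mu(|\nabla u|^2)\le e^{-c''N}$. By the spectral theorem, $\mu(|P_tu-u|^2)\le t\,\mu(|\nabla u|^2)$. So for $t\le e^{c''N/2}$,
$$\mu(|P_t\Phi_1|^2)^{1/2}\ge\mu(\Phi_1\cdot P_tu)\ge q_2-o(1).$$
By (23), $|\mu(\Phi_1)|^2=\langle R\rangle\le(q_2^2-q_0^2)/2$ with exponentially high probability. This proves (b).

**(c)** Choose the clusters independently of $H'$. Put $a=\frac12\beta\sqrt{2\epsilon-\epsilon^2}\,\xi(q_2)$, and call $\mathcal C_j$ *high* if $H'(y_j)>aN$. By independence, the expected $\mu$-mass of the high clusters is $o(1)$.

Now fix $x\in\mathcal C_j$ and tilt the law of $H'$ by $\exp(\beta\sqrt{2\epsilon-\epsilon^2}\,H'(x))$. Under this tilt, $H'(y_j)$ has mean at least $2aN$ and variance $N\xi(1)$. Let $m^\epsilon$ be the analogue of $m$ for the perturbed field. It follows that the clusters that are not high have expected $m^\epsilon$-mass at most $e^{-a^2N/(2\xi(1))}$. The total mass of $m^\epsilon$ is $e^{o(N)}$ in probability, so these clusters have $\mu_\beta^\epsilon$-mass $o(1)$.

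With high probability, $d\mu_\beta^\epsilon/d\mu\le e^{C\sqrt\epsilon N}$. For small $\epsilon$, the uncovered set therefore also has $\mu_\beta^\epsilon$-mass $o(1)$. Thus $\mu$ and $\mu_\beta^\epsilon$ concentrate on two sets at distance at least $\sigma\sqrt N$, which proves (c).

**(d)** Take $\beta+\epsilon<\beta_c$. We construct a nearly conserved quantity that distinguishes the two temperatures:
$$\Lambda(x)=\frac1N\log\int e^{\beta H(y)-AN(q_2-R(x,y))_+}\,\mu_0(dy).$$
If $\sup|H|\le CN$ and $A$ is a large constant, the region $R<q_1$ contributes a fraction at most $e^{-N}$ of this integral. Hence $|\nabla\Lambda|\le A(\varrho+e^{-N})$.

Under the planted law at inverse temperature $b$, given $X_0=x$, we have $H=bN\xi(R(x,\cdot))+\tilde H$, with $\tilde H$ distributed as $H$. By Gaussian concentration, $\Lambda(x)$ concentrates exponentially around a deterministic number $\lambda_N(b)$. Using the same $\tilde H$ at the two temperatures gives
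$$\lambda_N(\beta+\epsilon)-\lambda_N(\beta)\ge\beta\epsilon\,\xi(q_1)-o(1).$$
Transfer these concentration statements to $\mathbb P$, and compose $\Lambda$ with a Lipschitz step function. With probability $1-o(1)$, we obtain $u:\Sigma_N\to[0,1]$ such that
$$\mu_\beta(u)=o(1),\qquad\mu_{\beta+\epsilon}(u)=1-o(1),\qquad\mu_\beta(|\nabla u|^2)\le C_\epsilon e^{-c_0N}.$$
By (23), $c_0>0$ does not depend on $\epsilon$.

Consider the density of the annealed law with respect to the current Gibbs measure. Its supremum does not increase during a stage. It is multiplied by at most $e^{C(b'-b)N}$ when the inverse temperature moves from $b$ to $b'$. So it is always at most $e^{C\epsilon N}$.

A stage of duration $t$ at inverse temperature $b$ therefore changes the mean of $u$ by at most
$$e^{C\epsilon N}\big(t\,\mu_b(|\nabla u|^2)\big)^{1/2}\le C_\epsilon\sqrt t\;e^{(C'\epsilon-c_0/2)N}.$$
For $c\le c_0/10$ and small $\epsilon$, the total change over all stages is $o(1)$. The output law gives $u$ mean $o(1)$, while $\mu_{\beta+\epsilon}(u)=1-o(1)$. This proves (d). ∎
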